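\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pb}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[Subexponential localization]{Subexponential localization in the regime of positive Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we give a negative answer to a problem of Goldsheid and Sodin: for a general ergodic Schr\"odinger operator, the upper growth rate of the transfer matrices need not equal the Lyapunov exponent at all energies simultaneously. More precisely, we construct a bounded ergodic potential with Lipschitz integrated density of states, uniformly positive Lyapunov exponent and pure point spectrum, whose transfer matrices satisfy
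$$\log\|T_n(E)\|=O\big(|n|/(\log|n|)^{\kappa}\big)$$
at every eigenvalue $E$, for some $\kappa>0$. Thus no eigenfunction decays exponentially, even along a subsequence. We also show that only the power of the logarithm can be improved: for every bounded ergodic potential, such a bound with $\kappa>1$ fails at spectrally almost every energy of positive Lyapunov exponent.

The main difficulty is that every eigenvalue has to be resonant at every scale, while the resonances may destroy neither the Lyapunov exponent nor the point spectrum. We arrange the potential along Pascal's triangle, so that the growth of the transfer matrices is controlled by the probability that two random walks avoid each other. Localization then follows from a Wegner estimate in which each eigenvalue is given its own scale.
\end{abstract}

\maketitle

\section{introduction}

By an \emph{ergodic potential} we mean a sequence $V_\omega(n)=f(S^n\omega)$, $n\in\Z$, where $S$ is an invertible ergodic measure preserving transformation of a probability space $(\Omega,\P)$ and $f$ is a bounded real measurable function. It defines an operator on $\ell_2(\Z)$ by
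$$(H_\omega u)(n)=u(n+1)+u(n-1)+V_\omega(n)u(n).$$
For a solution $u$ of the difference equation $H_\omega u=Eu$ we write $U(n)=(u(n),u(n-1))^{t}$. The transfer matrices are determined by $U(n)=T_n(E,\omega)U(0)$. By the 1960 theorem of Furstenberg and Kesten \cite{FK}, for each energy $E$ there is a number $\gamma(E)\ge0$, the Lyapunov exponent, such that
\begin{equation}\label{eq:FK}
\lim_{|n|\to\infty}\frac1{|n|}\log\|T_n(E,\omega)\|=\gamma(E)\quad\text{for a.e. }\omega .
\end{equation}

If \eqref{eq:FK} holds at an eigenvalue with $\gamma(E)>0$, then the eigenfunction decays at the exponential rate $\gamma(E)$. This is behind the identification of $1/\gamma(E)$ with the localization length, which goes back to Borland \cite{Bor}. However, the null set in \eqref{eq:FK} depends on $E$, and the eigenvalues depend on $\omega$. As in the Wiener--Wintner theorem \cite{WW}, one needs a single null set for uncountably many parameters. For the limit itself this is impossible, since the lower limit vanishes on a residual subset of the spectrum (see \cite[Theorem 2]{GS} and the history given there). What may survive is the upper limit.

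\begin{definition}
An ergodic potential is called \emph{upper regular} if for a.e. $\omega$,
\begin{equation}\label{eq:upper}
\limsup_{n\to+\infty}\frac1n\log\|T_n(E,\omega)\|=\gamma(E)\quad\text{for all }E\in\R .
\end{equation}
\end{definition}

Two results towards \eqref{eq:upper} hold for all ergodic potentials. The first was obtained in 1983 by Craig and Simon \cite{CS}, who proved the inequality ``$\le$'' for all $E$ simultaneously. The second was obtained in 2007 by Simon \cite{Sim}: equality holds outside a random set of zero logarithmic capacity (see also \cite{GS}). He deduced that on $\{\gamma>0\}$ the half-line spectral measures are carried by a set of zero capacity; for whole-line and block operators see Wang, Zhang and Zhou \cite{WZZ}. So the second result gives no information at the energies which carry the spectral measure.

Full equality is known under additional hypotheses. Gorodetski and Kleptsyn \cite{GK} proved that i.i.d.\ potentials are upper regular. Goldsheid and Sodin \cite[Theorem 5]{GS} extended this, also for matrix-valued potentials, under an exponential large deviation assumption, and asked whether the assumption can be dropped. In the scalar bounded case their question \cite[Problem 1.11]{GS} is the following.

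\begin{pb}\label{pb}
Is every ergodic potential upper regular?
\end{pb}

\bigskip

Our first aim is to show that the answer is negative, and that \eqref{eq:upper} can fail as badly as possible at every eigenvalue of an operator with pure point spectrum.

\begin{thm}\label{th:Main1}
There is an absolute constant $\kappa>0$ such that for every $\lambda\ge100$ there is an ergodic potential with $|V_\omega|\le2\lambda$ and the following properties.
\begin{enumerate}[{\rm (1)}]
\item The density of states measure has a density bounded by $1/\lambda$. The Lyapunov exponent is continuous, and $\gamma(E)\ge\log(\lambda/2)-1>0$ for all $E\in\R$.
\item For a.e. $\omega$, the operator $H_\omega$ has pure point spectrum.
\item For a.e. $\omega$ and every $E\in\R$ for which $H_\omega u=Eu$ has a nonzero polynomially bounded solution, there is $C=C(E,\omega)$ such that
\begin{equation}\label{eq:sub}
\log\|T_n(E,\omega)\|\le \frac{C|n|}{(\log|n|)^{\kappa}},\qquad |n|\ge2 .
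\end{equation}
\end{enumerate}
\end{thm}

Since $\|U(0)\|\le\|T_n\|\,\|U(n)\|$, we obtain at once the next statement.

\begin{cor}\label{cor:1}
The potential of Theorem \ref{th:Main1} is not upper regular. Almost surely, $\ell_2(\Z)$ has a basis of eigenfunctions of $H_\omega$, and every eigenfunction satisfies
$$\lim_{|n|\to\infty}\frac1{|n|}\log\|U(n)\|=0,\qquad\text{although}\quad\inf_{E\in\R}\gamma(E)>0 .$$
\end{cor}

The closest earlier examples come from the almost Mathieu operator. Jitomirskaya and Liu \cite{JL} described how frequency resonances slow down the decay of its eigenfunctions. Avila, Jitomirskaya and Zhou \cite{AJZ} found parameters with positive Lyapunov exponent and pure point spectrum for which no eigenfunction obeys an exponential upper bound. For the latter conclusion it is enough that the decay be slow along a sparse sequence of sites, which is compatible with \eqref{eq:upper}. In Corollary \ref{cor:1} it is slow along every sequence.

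This difference is the source of the difficulty. One can suppress the growth of $T_n$ over a long range by repeating a word many times, but the growth resumes where the repetition ends. We use instead the recursion of Pascal's triangle, familiar from the Pascal adic transformation \cite{MP}, and separate the words by random barriers of growing length, as in the hierarchical potentials of Jona-Lasinio, Martinelli and Scoppola \cite{JMS}. A polynomially bounded solution forces a partial cancellation in the words containing the origin. By the recurrence of the random walk, all nearby words consist mostly of copies of those words, and the cancellations accumulate. The price is that every random variable occurs at a set of sites of positive density, so the usual proofs of localization do not apply. We exclude double resonances, in the spirit of von Dreifus and Klein \cite{DK}, using only four variables at each scale.

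\bigskip

It is natural to ask whether the growth can be much slower than \eqref{eq:sub}, for instance polynomial. Our second result shows that it cannot. Let $\mu_{\omega,x}$ be the spectral measure of $H_\omega$ and $\delta_x$. Then $\mu_\omega=\mu_{\omega,0}+\mu_{\omega,-1}$ is a maximal spectral measure.

\begin{thm}\label{th:Main2}
Let $V_\omega$ be any ergodic potential, and let $\phi$ be a positive nondecreasing sequence with $\sum_{n\ge1}\phi(n)/n^2<\infty$. Then for a.e. $\omega$ and $\mu_\omega$-a.e. $E$ with $\gamma(E)>0$,
$$\limsup_{n\to+\infty}\frac{\log\|T_n(E,\omega)\|}{\phi(n)}=\limsup_{n\to+\infty}\frac{\log\|T_{-n}(E,\omega)\|}{\phi(n)}=\infty .$$
\end{thm}

\begin{cor}\label{cor:2}
Under the same assumptions, for a.e. $\omega$, every eigenfunction of $H_\omega$ whose eigenvalue satisfies $\gamma(E)>0$ obeys
$$\liminf_{n\to+\infty}\frac{\log\|U(\pm n)\|}{\phi(n)}=-\infty .$$
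\end{cor}

One may take $\phi(n)=n/(\log n)^{1+\varepsilon}$ for large $n$. Thus a positive Lyapunov exponent always forces almost exponential decay along a subsequence, and Theorem \ref{th:Main1} is false for every $\kappa>1$. We do not determine the optimal $\kappa$.

\section{preliminaries}

\subsection{Transfer matrices and the density of states}
Our reference for the standard facts is \cite{CFKS}. For a finite word $W=v_1\cdots v_n$ of real numbers put
$$M_E(W)=A_E(v_n)\cdots A_E(v_1),\qquad A_E(v)=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix}.$$
If $W$ is the restriction of $V_\omega$ to $[p,q)$, then $M_E(W)=T_qT_p^{-1}$. These matrices have determinant one, so each has the same norm as its inverse. For an interval $Q\subset\Z$ we denote by $H_Q$ the compression of $H_\omega$ to $\ell_2(Q)$. The upper left entry of $T_N(z,\omega)$ is $\det(z-H_{[0,N)})$.

The density of states measure is $\cN=\E\,\mu_{\omega,0}$. It is almost surely the weak limit of the normalized eigenvalue counting measures $\cN_N$ of $H_{[0,N)}$, and the Thouless formula states that
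\begin{equation}\label{eq:Thouless}
\gamma(E)=\int\log|E-E'|\,d\cN(E')\quad\text{for all }E .
\end{equation}

We need spectral averaging for projections of arbitrary rank. This is well known (cf. \cite{CH}), and we include the short proof.

\begin{lem}\label{lem:average}
Let $H$ be a bounded self-adjoint operator, $P$ an orthogonal projection and $\varphi$ a unit vector in the range of $P$. If $\mu^s$ is the spectral measure of $H+sP$ and $\varphi$, then $\int_\R\mu^s\,ds$ is the Lebesgue measure.
\end{lem}

\begin{proof}
Let $\operatorname{Im}z>0$. By the Schur complement formula, $P(H+sP-z)^{-1}P=(s+B)^{-1}$ on the range of $P$, where $B$ is bounded, independent of $s$, and $\operatorname{Im}B\le-\operatorname{Im}z$. The function $\langle\varphi,(s+B)^{-1}\varphi\rangle-(s-i)^{-1}$ is analytic on $\{\operatorname{Im}s\le0\}$ and is $O(|s|^{-2})$, so its integral over $\R$ vanishes. Hence $\iint\operatorname{Im}(E-z)^{-1}d\mu^s(E)\,ds=\pi$ for all such $z$, and a measure is determined by its Poisson integral.
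\end{proof}

\subsection{The potential}\label{ss:model}
Fix $\lambda\ge100$. A \emph{scenery} is a family $a=(a(k,t))_{k\ge0,\,t\in\Z}$ of random words, where $a(k,t)$ has $4(k+1)$ letters and all the letters of all the words are independent. The first $2(k+1)$ letters of $a(k,t)$, called its positive half, are uniform on $[\lambda,2\lambda]$. The others, its negative half, are uniform on $[-2\lambda,-\lambda]$.

Let $X$ be the set of $2$-adic integers $x=\sum_{j\ge0}x_j2^j$ which do not belong to $\Z$, equipped with the Haar measure. The digits $x_j$ are independent fair bits, and both values occur infinitely often. Let $\val(x)=\min\{j:x_j=1\}$. Note that $y$ and $y-1$ differ only in the digits $0,\dots,\val(y)$. Hence for $y\in x+\Z$ the sum
$$\sigma_x(y)=\sum_{j\ge0}(y_j-x_j)$$
has finitely many nonzero terms.

\begin{definition}
Let $\Omega=\{(x,a,i):0\le i<4(\val(x)+1)\}$, and let $\P$ be the normalized restriction to $\Omega$ of the product of the Haar measure, the law of $a$ and the counting measure. For $\omega=(x,a,i)$, the potential $V_\omega$ is the concatenation, in the natural order, of the \emph{blocks}
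$$B_y=a\big(\val(y),\sigma_x(y)\big),\qquad y\in x+\Z,$$
placed so that $B_x$ begins at the site $-i$.
\end{definition}

The normalization is possible because $\val$ is integrable. Under $\P$, the scenery is independent of $(x,i)$, and the law of $x$ is equivalent to the Haar measure.

\begin{lem}\label{lem:ergodic}
$V_\omega$ is an ergodic potential.
\end{lem}

\begin{proof}
Let $(\theta a)(k,t)=a(k,t+1)$ and $R(x,a)=(x+1,\theta^{\sigma_x(x+1)}a)$. Then $R$ is invertible and measure preserving, and $R^m(x,a)=(x+m,\theta^{\sigma_x(x+m)}a)$. Let $S$ be the Kakutani tower over $R$ of height $4(\val(x)+1)$, and let $f(x,a,i)$ be the letter of $a(\val(x),0)$ with index $i$. Then $V_\omega(n)=f(S^n\omega)$, and it suffices to show that $R$ is ergodic.

Let $F(x,a)=g(x)h(a)$ with $|g|,|h|\le1$, where $h$ has mean zero and depends only on the words $a(k,t)$ with $|t|\le r$. Then $|\langle F\circ R^m,F\rangle|$ is at most the measure of $\{x:|\sigma_x(x+m)|\le2r\}$. The points $y=x+m$, $0\le m<2^k$, have at most two different tails $(y_j)_{j\ge k}$. So at most $2(4r+1)\binom{k}{\lfloor k/2\rfloor}=o(2^k)$ of them satisfy $|\sigma_x(y)|\le2r$. By the mean ergodic theorem, $F$ is orthogonal to the invariant functions. Hence an invariant function depends only on $x$, and it is constant because $x\mapsto x+1$ is ergodic.
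\end{proof}

We next describe the hierarchical structure. Let $W_0(t)$ be the empty word and
\begin{equation}\label{eq:Pascal}
W_{k+1}(t)=W_k(t)\;a(k,t+1)\;W_k(t+1).
\end{equation}
The length of $W_k(t)$ is $4(2^{k+1}-k-2)\le2^{k+3}$. By induction on $k$, if $\val(y)\ge k$, then the blocks strictly between $B_y$ and $B_{y+2^k}$ form the word $W_k(\sigma_x(y))$. Put
$$x^{(k)}=\sum_{j\ge k}x_j2^j,\qquad t_k=\sigma_x(x^{(k)})=-(x_0+\dots+x_{k-1}).$$
Let $\Lambda_k$ be the set of sites strictly between $B_{x^{(k)}}$ and $B_{x^{(k)}+2^k}$. It carries the word $W_k(t_k)$, and it contains the origin when $k>\val(x)$. These intervals increase to $\Z$. If $x_k=0$, then $\Lambda_{k+1}$ is obtained from $\Lambda_k$ by attaching on the right a block of length $4(k+1)$ and the word $W_k(t_k+1)$. If $x_k=1$, one attaches on the left such a block and the word $W_k(t_k-1)$.

Finally, for a.e. $x$ and all large $k$,
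\begin{equation}\label{eq:regular}
\val(x+m)\le k+2\log_2k\quad\text{whenever }|m|\le2^{k+1}.
\end{equation}
Indeed, \eqref{eq:regular} fails with probability at most $5k^{-2}$, and the Borel--Cantelli lemma applies.

\subsection{A lemma on random walks}
Let $\beta=(\beta_n)_{n\ge1}$ and $\xi=(\xi_n)_{n\ge1}$ be independent sequences of independent fair bits. For $d\in\Z$ let
$$D_n=d+\sum_{i=1}^n(\xi_i-\beta_i).$$
We say that the walk is \emph{caught by time $m$} if $D_n=0$ and $\beta_{n+1}\ne\beta_{n+2}$ for some $0\le n\le m-2$. Let $q_m(d)$ be the conditional probability, given $\beta$, that it is not caught by time $m$.

We need $q_m(d)$ to be small outside an event of summable probability, and we obtain this from a high moment. That such a survival exponent becomes large with the number of walks is a phenomenon known from Kesten's work \cite{Kes} on Brownian pursuit.

\begin{lem}\label{lem:walk}
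There is an integer $p\ge10$ such that $\E\,q_m(d)^p\le2m^{-4}$ for all large $m$ and all $|d|\le2m^{1/4}$.
\end{lem}

\begin{proof}
Step 1. We claim that for all $L,\delta>0$ there is an even $p\ge10$ such that
\begin{equation}\label{eq:onescale}
\E\,q_{2n}(d)^{p/2}\le\delta\quad\text{for all large $n$ and all }|d|\le2L\sqrt n .
\end{equation}
Choose $L'$ so that $|\sum_{i\le n}\beta_i-n/2|\le L'\sqrt n$ with probability at least $1-\delta/3$. For such $\beta$ and large $n$, the central limit theorem for $\xi$ shows that $dD_n\le0$ with conditional probability at least $2c$, where $c=c(L,L')>0$. The steps of $D$ lie in $\{-1,0,1\}$, so in this case $D$ visits $0$ by time $n$.

Under the joint law of $(\beta,\xi)$ the walk $D$ is recurrent, and each visit to $0$ is followed by two different bits of $\beta$ with probability $1/2$. Hence $\E\,q_n(0)\to0$. By the strong Markov property, the event that $D$ visits $0$ by time $n$ but is not caught by time $2n$ has probability at most $\E\,q_n(0)$. For large $n$, Markov's inequality shows that its conditional probability given $\beta$ is at most $c$, outside a set of $\beta$ of probability $\delta/3$. Thus $q_{2n}(d)\le1-c$ with probability at least $1-2\delta/3$. Choosing $p$ with $(1-c)^{p/2}\le\delta/3$ gives \eqref{eq:onescale}.

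Step 2. Take $p$ walks $D^1,\dots,D^p$ started at $d$, with the same $\beta$ and independent copies of $\xi$. Then $\E\,q_m(d)^p$ is the probability that none of them is caught by time $m$. Put $n_i=3^i\lceil\sqrt m\rceil$, and let $N$ be the largest index with $n_N\le m$. For large $m$ we have $3^N\ge m^{1/3}$. Define
$$Z_i=\frac1p\sum_{r=1}^p\frac{|D^r_{n_i}|}{\sqrt{n_i}} .$$
With $\Delta_0=D^1_{n_0}$ and $\Delta_i=D^1_{n_i}-D^1_{n_{i-1}}$ we have
$$\sum_{i<N}\frac{|D^1_{n_i}|}{\sqrt{n_i}}\le3\sum_{i<N}\frac{|\Delta_i|}{\sqrt{n_i}} .$$
The terms on the right are independent. They are uniformly subgaussian, by Hoeffding's inequality and $|d|\le2\sqrt{n_0}$. By convexity, $\E\exp(\sum_{i<N}Z_i)\le C_0^N$ with an absolute constant $C_0$, which in particular does not depend on $p$. Fix $L$ with $C_0e^{-L/2}\le3^{-12}$, and let $\chi_i$ be the indicator of $\{Z_i\le L\}$. Then
\begin{equation}\label{eq:far}
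\P\Big(\sum_{i<N}\chi_i<N/2\Big)\le\P\Big(\sum_{i<N}Z_i>LN/2\Big)\le3^{-12N}.
\end{equation}

Now take $\delta=3^{-24}$ and $p$ as in Step 1. Let $\mathcal S_i$ be the event that no walk is caught by time $n_i$, and let $\mathcal F_i$ be generated by all the bits up to time $n_i$. If $\chi_i=1$, at least $p/2$ of the walks satisfy $|D^r_{n_i}|\le2L\sqrt{n_i}$. As $n_{i+1}-n_i=2n_i$, H\"older's inequality and \eqref{eq:onescale} give
$$\P(\mathcal S_{i+1}\,|\,\mathcal F_i)\le\delta^{\chi_i}\one_{\mathcal S_i}.$$
By iteration, $\E[\one_{\mathcal S_N}\delta^{-\sum_{i<N}\chi_i}]\le1$. Together with \eqref{eq:far} this yields $\P(\mathcal S_N)\le\delta^{N/2}+3^{-12N}\le2m^{-4}$.
\end{proof}

\section{proof of Theorem \ref{th:Main1}}

Throughout this section $V_\omega$ is the potential of Section \ref{ss:model}, and $\kappa=1/p$ with $p$ from Lemma \ref{lem:walk}. We first bound the transfer matrices, then exclude double resonances, and finally deduce that the spectrum is pure point. The estimate of the Lyapunov exponent is short and is left to the end.

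\subsection{Subexponential growth}
Apply Lemma \ref{lem:walk} with $m=\lfloor k/2\rfloor$ and $\beta_n=x_{k-n}$, $1\le n\le m$. By Markov's inequality, $q_m(d)>m^{-\kappa}$ has probability at most $2m^{-3}$. Summing over $d$ and $k$, we see that for a.e. $x$ and all large $k$,
\begin{equation}\label{eq:quenched}
q_m(d)\le m^{-\kappa}\quad\text{for all }|d|\le k^{1/4}.
\end{equation}

Fix $\omega$ such that \eqref{eq:regular} and \eqref{eq:quenched} hold for large $k$. Fix $E\in\R$ with a nonzero polynomially bounded solution $u$, which we may take real with $\|U(0)\|=1$. In this subsection $C$ may depend on $\omega$, $E$ and $u$, and may change from line to line. Put
$$g_k(t)=2^{-k}\log\|M_E(W_k(t))\|,\qquad G_k=\max_{|t-t_k|\le k^{1/4}}g_k(t).$$
Then $0\le g_k(t)\le C$, and \eqref{eq:Pascal} gives
\begin{equation}\label{eq:submean}
g_{k}(t)\le\tfrac12\big(g_{k-1}(t)+g_{k-1}(t+1)\big)+Ck2^{-k}.
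\end{equation}
For the word which contains the origin, the solution $u$ gives a better bound.

\begin{lem}\label{lem:cancel}
If $j$ is large and $x_{j-1}\ne x_{j-2}$, then
$$g_j(t_j)\le\tfrac34\max_{j/2\le i<j}G_i+C2^{-j/2}.$$
\end{lem}

\begin{proof}
Write $\Lambda_j=[l,r)$ and $G=\max_{j/2\le i<j}G_i$. The interval $[0,r)$ consists of a part of $\Lambda_{\lceil j/2\rceil}$ and, for each $i\in[j/2,j)$ with $x_i=0$, of a block of length $4(i+1)$ and the word $W_i(t_i+1)$. One of the indices $j-1$, $j-2$ does not occur, so
$$\log\|T_r\|\le G\sum_{i<j,\ x_i=0}2^i+C2^{j/2}\le\tfrac34\,2^jG+C2^{j/2}.$$
The same bound holds for $\log\|T_l\|$, using the indices with $x_i=1$.

Let $e=U(0)$, and let $e_\perp$ be a unit vector orthogonal to it. Since $\det T_l=1$, the row vector $e_\perp^tT_l^{-1}$ has norm $\|T_le\|$. Inserting the identity matrix $ee^t+e_\perp e_\perp^t$, we obtain
$$\|M_E(W_j(t_j))\|=\|T_rT_l^{-1}\|\le\|U(r)\|\,\|T_l\|+\|T_r\|\,\|U(l)\| .$$
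As $u$ is polynomially bounded, $\|U(r)\|$ and $\|U(l)\|$ are at most $e^{Cj}$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:growth}
The estimate \eqref{eq:sub} holds at $E$.
\end{prop}

\begin{proof}
Step 1. We show that $G_k\le Ck^{-\kappa}$. Let $k$ be large, $m=\lfloor k/2\rfloor$ and $t=t_k+d$ with $|d|\le k^{1/4}$. For independent fair bits $\xi_n$ put
$$Y_n=g_{k-n}(t+\xi_1+\dots+\xi_n),\qquad0\le n\le m .$$
With $\beta_n=x_{k-n}$ we have $t_{k-n}=t_k+\beta_1+\dots+\beta_n$, and so $Y_n=g_{k-n}(t_{k-n}+D_n)$. Let $\tau$ be the first $n\le m-2$ with $D_n=0$ and $\beta_{n+1}\ne\beta_{n+2}$, and let $\tau=m$ if there is none. Since $x$ is fixed, $\tau$ is a stopping time for $\xi$. By \eqref{eq:submean} and optional stopping,
$$g_k(t)\le\E_\xi Y_\tau+Ck2^{-k/2}.$$
If $\tau<m$, then $Y_\tau=g_j(t_j)$ with $j=k-\tau\in[k/2,k]$ and $x_{j-1}\ne x_{j-2}$, so Lemma \ref{lem:cancel} applies. The event $\tau=m$ has probability $q_m(d)\le m^{-\kappa}$. Therefore
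$$G_k\le\tfrac34\max_{k/4\le i<k}G_i+Ck^{-\kappa}$$
for all large $k$. Since $\kappa\le1/10$, we have $\frac34\cdot4^\kappa<1$, and the claim follows by induction.

Step 2. Let $|n|$ be large. The site $n$ lies in a block $B_{x+s}$ with $2^k\le|s|<2^{k+1}$, where $k$ is large and $2^k\le|n|$. Put $j=k-\lceil\log_2k\rceil$. There are at most $2^{k+1-j}+1\le4k+1$ points $y$ between $x$ and $x+s$ with $\val(y)\ge j$, and by \eqref{eq:regular} their blocks have length at most $Ck$. Removing these blocks from the interval between $0$ and $n$ leaves two end pieces of length at most $2^{j+3}$, and at most $2^{k+1-j}$ complete words $W_j(\sigma_x(y))$.

By \eqref{eq:regular} again, such a point $y$ can differ from $x^{(j)}$ only in the digits between $j$ and $k+2\log_2k$. Hence
$$|\sigma_x(y)-t_j|\le3\log_2k+2\le j^{1/4}.$$
It follows that
$$\log\|T_n\|\le2^{k+1}G_j+C2^j+Ck^2\le C2^kk^{-\kappa}\le C|n|(\log|n|)^{-\kappa}.\qedhere$$
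\end{proof}

\subsection{Absence of double resonances}\label{ss:res}
We consider the energies $E\le0$, for which the positive halves of the blocks act as barriers. Fix $(x,i)$ such that \eqref{eq:regular} holds for large $k$. Probabilities now refer to the scenery.

The \emph{cut} of a block is the midpoint of its positive half; it lies between two sites. Let $Q_k$ be the interval between the cuts of $B_{x^{(k)}}$ and $B_{x^{(k)}+2^k}$, and let $Q_k'=Q_{k+1}\setminus Q_k$. Thus $Q_{k+1}$ is the union of two adjacent intervals $Q_k$ and $Q_k'$, which we call the \emph{cells} of level $k$. We put
$$N=2^{k+5},\qquad\rho=2^{-3k},\qquad\eta=2^{-10k}.$$
By \eqref{eq:regular}, $|Q_{k+1}|\le N$ for large $k$.

Let $Q=[l,r]$ be a cell of level $k$. The potential is at least $\lambda$ on its first $k+1$ and its last $k+1$ sites. We call $l+k$ and $r-k$ its \emph{marked sites}. The three blocks whose cuts bound the two cells have valuations $k$, $k+1$ and at least $k+2$, whereas the other blocks meeting $Q_{k+1}$ have valuation less than $k$. Consequently, the letter of the scenery at a marked site occurs at no other site of $Q_{k+1}$.

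Let $(\psi_j)$ be a real orthonormal basis of eigenfunctions of $H_Q$, with eigenvalues $E_j$, and set
$$b_j=\psi_j(l)^2+\psi_j(r)^2,\qquad w_j=\psi_j(l+k)^2+\psi_j(r-k)^2 .$$
Note that $\sum_jb_j=2$. We call the index $j$ \emph{low} if $E_j\le\lambda/2$. In that case the eigenvalue equation and the Dirichlet condition give inductively
$$|\psi_j(l+s+1)|\ge(\lambda/2-1)|\psi_j(l+s)|\ge2^5|\psi_j(l+s)|,\qquad0\le s<k,$$
and similarly at the right end. Also, $|\psi_j(n)|\le(4\lambda+3)^N|\psi_j(l)|$ on $Q$. Hence
\begin{equation}\label{eq:bw}
N^{-1}(4\lambda+3)^{-2N}\le b_j\le\eta\,w_j\quad\text{for every low }j .
\end{equation}
To each low index we attach the interval $I_j=[E_j-2\rho w_j,\,E_j+2\rho w_j]$. Let $\Sigma(Q)$ be the union of these intervals.

\begin{lem}\label{lem:disjoint}
Almost surely, $\Sigma(Q_k)\cap\Sigma(Q_k')=\emptyset$ for all large $k$.
\end{lem}

\begin{proof}
Let $Q$ be one of the two cells, and condition on all the letters except those at its marked sites. This fixes the intervals of the other cell. Let $\mu=\sum_jw_j\delta_{E_j}$ be the sum of the spectral measures of $H_Q$ at the marked sites. By Lemma \ref{lem:average}, $\E\,\mu(J)\le2|J|/\lambda$ for every interval $J$.

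Fix a real number $E$. Suppose that $E\in I_j$, and let $s\ge0$ be the integer with $2^{-s-1}<w_j\le2^{-s}$. Then
$$\mu\big([E-2^{1-s}\rho,\,E+2^{1-s}\rho]\big)>2^{-s-1}.$$
For a given $s$ this has probability at most $16\rho/\lambda$. By \eqref{eq:bw} there are at most $C_\lambda N$ possible values of $s$. Thus $\P(E\in\Sigma(Q))\le C_\lambda N\rho$.

If two closed intervals meet, one of them contains an endpoint of the other. We apply the last bound to each endpoint belonging to the other cell, and then exchange the roles of the cells. This gives
$$\P\big(\Sigma(Q_k)\cap\Sigma(Q_k')\ne\emptyset\big)\le4C_\lambda N^2\rho=O(2^{-k}),$$
and the Borel--Cantelli lemma finishes the proof.
\end{proof}

\subsection{Pure point spectrum}
We say that a function $\psi$ on $\Z$ is \emph{confined} to $[l,r]$ if $|\psi(l-1)|\le|\psi(l)|$ and $|\psi(r+1)|\le|\psi(r)|$. The next lemma passes this property from one scale to the scale below.

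\begin{lem}\label{lem:step}
Let $k\ge8$, $|Q_{k+1}|\le N$ and $\Sigma(Q_k)\cap\Sigma(Q_k')=\emptyset$. Let $\psi\in\ell_2(\Z)$ be real with $\|\psi\|\le1$. Suppose that $\psi$ is confined to $Q_{k+1}$ and satisfies $H_\omega\psi=E\psi$ at every site of $Q_{k+1}$, where $E\le0$. Then the two cells of level $k$ can be named $Q$ and $\widetilde Q$ so that
$$\psi\text{ is confined to }Q\qquad\text{and}\qquad\|\one_{\widetilde Q}\psi\|\le16^{-k}.$$
\end{lem}

\begin{proof}
For a cell $Q=[l,r]$ put
$$\operatorname{in}(Q)=\big(\psi(l)^2+\psi(r)^2\big)^{1/2},\qquad\operatorname{out}(Q)=\big(\psi(l-1)^2+\psi(r+1)^2\big)^{1/2},$$
and $c_j=\langle\psi_j,\one_Q\psi\rangle$. The equation on $Q$ reads $(E-E_j)c_j=\psi_j(l)\psi(l-1)+\psi_j(r)\psi(r+1)$. Hence
\begin{equation}\label{eq:coeff}
|E-E_j|\,|c_j|\le\sqrt{b_j}\,\operatorname{out}(Q).
\end{equation}
Call $j$ \emph{resonant} if it is low and $|E-E_j|\le\rho w_j$. If $j$ is not low, then $|E-E_j|\ge\lambda/2$. So by \eqref{eq:bw},
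$$\sum_{j\text{ not resonant}}\frac{b_j}{|E-E_j|}\le\frac4\lambda+\frac{N\eta}\rho\le\frac14 .$$
Since $\operatorname{in}(Q)\le\sum_j|c_j|\sqrt{b_j}$ and $\sum_jc_j^2\le1$, we obtain for each of the two cells
\begin{equation}\label{eq:inout}
\operatorname{in}(Q)\le\tfrac14\operatorname{out}(Q)+\Big(\sum_{j\text{ resonant}}b_j\Big)^{1/2}.
\end{equation}

By hypothesis, at least one cell has no resonant index. Call it $\widetilde Q$, mark its spectral data with a tilde, and call the other cell $Q$. Let $h$ and $\tilde h$ be the values of $|\psi|$ at the adjacent endpoints of $Q$ and $\widetilde Q$ respectively, and let $\tilde h_1$ be its value at the other endpoint of $\widetilde Q$. As $\psi$ is confined to $Q_{k+1}$, we have $\operatorname{out}(\widetilde Q)^2\le h^2+\tilde h_1^2$. Then \eqref{eq:inout} for $\widetilde Q$ gives
$$16(\tilde h^2+\tilde h_1^2)\le h^2+\tilde h_1^2 .$$
Therefore $\tilde h\le h$ and $\tilde h_1\le h$. It follows that $\psi$ is confined to $Q$, and that $\operatorname{out}(\widetilde Q)^2\le2\operatorname{in}(Q)^2$. In particular $\operatorname{out}(Q)\le\operatorname{in}(Q)$, and \eqref{eq:inout} for $Q$ yields
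\begin{equation}\label{eq:out}
\operatorname{out}(\widetilde Q)^2\le4\sum_{j\text{ resonant}}b_j .
\end{equation}

If $Q$ has no resonant index, then $\psi$ vanishes on $\widetilde Q$ by \eqref{eq:out} and \eqref{eq:coeff}. Otherwise let $w$ be the largest of the $w_j$ with $j$ resonant. Then $\operatorname{out}(\widetilde Q)^2\le4N\eta w$. Since $\Sigma(Q)$ and $\Sigma(\widetilde Q)$ are disjoint, every low index $j$ of $\widetilde Q$ satisfies
$$|E-\widetilde E_j|\ge\rho(w+\tilde w_j)\ge\rho\sqrt{w\tilde w_j}.$$
Using \eqref{eq:coeff}, \eqref{eq:bw} and $w\le1$, we conclude that
\begin{align*}
\|\one_{\widetilde Q}\psi\|^2&\le\operatorname{out}(\widetilde Q)^2\sum_j\frac{\tilde b_j}{|E-\widetilde E_j|^2}\le4N\eta w\Big(\frac8{\lambda^2}+\frac{N\eta}{\rho^2w}\Big)\\
&\le2^{7-9k}+2^{12-12k}\le2^{-8k}.\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{prop:pp}
Almost surely, $H_\omega$ has pure point spectrum.
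\end{prop}

\begin{proof}
By Lemma \ref{lem:disjoint}, the hypotheses of Lemma \ref{lem:step} on the cells almost surely hold at all large levels. Fix a site $n$. Let $k$ be so large that $n\in Q_k$ and these hypotheses hold from the level $k-1$ on, and let $K>k$.

Let $\psi$ run over those members of a real orthonormal eigenbasis of $H_{Q_K}$ whose eigenvalues are nonpositive, extended by zero to $\Z$. Each $\psi$ is confined to $Q_K$. Let $j(\psi)$ be the least $j\in[k,K]$ such that
$$\psi\text{ is confined to }Q_s\quad\text{and}\quad\|\one_{Q_s'}\psi\|\le16^{-s}\qquad\text{for all }j\le s<K .$$
If $j(\psi)=j$, then $\|\one_{\Z\setminus Q_j}\psi\|\le2\cdot16^{-j}$, and so $\|\one_{Q_j}\psi\|^2\ge1/2$. By Bessel's inequality there are at most $2|Q_j|\le2^{j+5}$ such $\psi$. If moreover $j>k$, then Lemma \ref{lem:step} at the level $j-1$ and the minimality of $j$ give $|\psi(n)|\le\|\one_{Q_{j-1}}\psi\|\le16^{1-j}$. Whether $j=k$ or $j>k$, we thus have $|\psi(n)|\,\|\one_{\Z\setminus Q_k}\psi\|\le16^{1-j}$. Hence
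$$\sum_\psi|\psi(n)|\,\|\one_{\Z\setminus Q_k}\psi\|\le\sum_{j\ge k}2^{j+5}16^{1-j}\le2^{10}\,8^{-k}.$$

Let $F$ be a continuous function which vanishes on $[0,\infty)$, with $|F|\le1$. The last estimate bounds $\|\one_{\Z\setminus Q_k}e^{-itH_{Q_K}}F(H_{Q_K})\delta_n\|$ uniformly in $t$ and $K$. Since $H_{Q_K}\oplus0\to H_\omega$ strongly as $K\to\infty$, we get
$$\sup_{t\in\R}\|\one_{\Z\setminus Q_k}e^{-itH_\omega}F(H_\omega)\delta_n\|\le2^{10}\,8^{-k}$$
for all large $k$. Thus the orbit of $F(H_\omega)\delta_n$ is relatively compact. By the RAGE theorem \cite{CFKS}, this vector lies in the closed span of the eigenfunctions. As $F$ and $n$ are arbitrary, the continuous parts of the spectral measures vanish on $(-\infty,0)$.

For $E\ge0$ we place the cuts at the midpoints of the negative halves, and call $j$ low if $E_j\ge-\lambda/2$. Lemmas \ref{lem:disjoint} and \ref{lem:step} and the argument above then apply without further change. The single point $0$ carries no continuous measure, so the proof is complete.
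\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{th:Main1}]
The potential is ergodic by Lemma \ref{lem:ergodic}. Assertions (2) and (3) are Propositions \ref{prop:pp} and \ref{prop:growth}. To prove (1), condition on $(x,i)$ and on all the letters of the scenery except the letter $s$ found at the origin. Then $H_\omega=H+sP$, where $P$ is the projection onto the sites at which this letter occurs, and $s$ is uniform on an interval of length $\lambda$. Lemma \ref{lem:average} gives $\cN(J)\le|J|/\lambda$ for every Borel set $J$. By \eqref{eq:Thouless}, $\gamma$ is the convolution of a locally integrable function with a bounded compactly supported one, so it is continuous. Finally, among the probability densities bounded by $1/\lambda$, the integral in \eqref{eq:Thouless} is smallest for the uniform density on $[E-\lambda/2,E+\lambda/2]$. Therefore
$$\gamma(E)\ge\frac1\lambda\int_{-\lambda/2}^{\lambda/2}\log|s|\,ds=\log\frac\lambda2-1 .\qedhere$$
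\end{proof}

\section{proof of Theorem \ref{th:Main2}}

In this section $V_\omega$ is an arbitrary ergodic potential. Replacing $\phi(n)$ by $\phi(n)+\sqrt n$, we may assume that $\phi(n)\ge\sqrt n$. Monotonicity and summation by parts give
\begin{equation}\label{eq:phi}
\frac{\phi(n)}n\to0\qquad\text{and}\qquad\varepsilon_m:=\sum_{n\ge m}\frac{\phi(n+1)-\phi(n)}n\to0 .
\end{equation}
For a site $x\in\Z$ define the closed set
$$K_x=\big\{E\in\R:\ \|T_n(E,S^x\omega)\|\le e^{\phi(n)}\text{ for all }n\ge1\big\}.$$

Upper bounds on transfer matrices are known to imply lower bounds on the spacing of eigenvalues; see Last and Simon \cite{LS}. We need a version of this principle for spectral measures.

\begin{lem}\label{lem:repulsion}
Let $I\subset\Z$ be an interval of at most $n$ sites, and let $J\subset\R$ be an interval of length at most $e^{-3\phi(n)}$. Then
$$\sum_{x\in I}\mu_{\omega,x}(J\cap K_x)\le3 .$$
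\end{lem}

\begin{proof}
We may assume that $J\cap K_x\ne\emptyset$ for some $x\in I$. Let $x_0$ be the leftmost such site, and pick $E\in J\cap K_{x_0}$. At the energy $E$, the transfer matrix between any two sites of $[x_0,x_0+n]$ has norm at most $e^{2\phi(n)}$.

Let $P=\one_J(H_\omega)$, and let $\Pi\le P$ be the projection onto the span of $P\delta_{x_0}$ and $P\delta_{x_0-1}$. A unit vector $\psi$ in the range of $P-\Pi$ satisfies
$$\psi(x_0)=\psi(x_0-1)=0\qquad\text{and}\qquad\|(H_\omega-E)\psi\|\le e^{-3\phi(n)}.$$
By variation of constants, for $x_0\le x<x_0+n$,
$$|\psi(x)|\le e^{2\phi(n)}\sum_{x_0\le y<x}|((H_\omega-E)\psi)(y)|\le\sqrt n\,e^{-\phi(n)}.$$
This means that $\|(P-\Pi)\delta_x\|^2\le ne^{-2\phi(n)}$. The sum in the statement is therefore at most
$$\sum_{x_0\le x<x_0+n}\|P\delta_x\|^2\le\operatorname{tr}\Pi+n^2e^{-2\sqrt n}\le3 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Main2}]
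Consider the measures
$$\nu_N=\frac1N\sum_{x=-N}^{-1}\one_{K_x}\,\mu_{\omega,x},\qquad\nu=\E\big[\one_{K_0}\,\mu_{\omega,0}\big].$$
They have mass at most one and are supported in a fixed compact interval. By Birkhoff's theorem, applied to a countable dense set of continuous test functions, $\nu_N\to\nu$ weakly for a.e. $\omega$. Fix such an $\omega$ for which also $\cN_N\to\cN$. Put $r_n=\frac12e^{-3\phi(n)}$ and
$$\ell_n(E,E')=\log\max(|E-E'|,r_n).$$

Step 1. Let $E\in K_x$ with $-N\le x\le-1$. At this energy, the transfer matrices between sites of $[0,N]$ have norm at most $L=e^{2\phi(2N)}$. Expanding the product of the one-step matrices at $z=E+ir_{2N}$ in powers of $z-E$, we find
$$|\det(z-H_{[0,N)})|\le\|T_N(z,\omega)\|\le L(1+Lr_{2N})^N\le2L .$$
Since $\log|z-E'|\ge\ell_{2N}(E,E')$ for real $E'$, it follows that
\begin{equation}\label{eq:small}
\iint\ell_{2N}(E,E')\,d\cN_N(E')\,d\nu_N(E)\le\frac{2\phi(2N)+\log2}N .
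\end{equation}

Step 2. For $n\le2N$, the set $[-N,-1]$ is covered by at most $2N/n$ intervals of $n$ sites. By Lemma \ref{lem:repulsion}, $\nu_N([E'-r_n,E'+r_n])\le6/n$ for every $E'$. Hence, for $m<2N$ and every $E'$,
\begin{align*}
\int(\ell_m-\ell_{2N})(E,E')\,d\nu_N(E)&=\int_{r_{2N}}^{r_m}\nu_N\big((E'-r,E'+r)\big)\frac{dr}r\\
&\le\sum_{n=m}^{2N-1}\frac6n\log\frac{r_n}{r_{n+1}}\le18\,\varepsilon_m .
\end{align*}
We integrate this against $\cN_N$ and add \eqref{eq:small}. As $\ell_m$ is continuous, we can let $N\to\infty$. By \eqref{eq:Thouless} and \eqref{eq:phi} we obtain
$$\int\gamma\,d\nu\le\iint\ell_m\,d\cN\,d\nu\le18\,\varepsilon_m .$$
Letting $m\to\infty$ gives $\int\gamma\,d\nu=0$. By stationarity, almost surely
\begin{equation}\label{eq:null}
\mu_{\omega,x}\big(K_x\cap\{\gamma>0\}\big)=0\quad\text{for all }x\in\Z .
\end{equation}

Step 3. Apply \eqref{eq:null} with $j\phi$ in place of $\phi$, for each positive integer $j$. If $\log\|T_n(E,\omega)\|=O(\phi(n))$ as $n\to+\infty$, then for some $j$ the energy $E$ belongs to the corresponding sets $K_0$ and $K_{-1}$. So the energies with this property and with $\gamma(E)>0$ form a $\mu_\omega$-null set. This is the assertion for $T_n$.

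The reflected potential $V_\omega(-1-n)$ is ergodic, and has the same $\mu_\omega$ and the same $\gamma$. Since $A_E(v)^{-1}$ is conjugate to $A_E(v)$ by the exchange of coordinates, its $n$-th transfer matrix has norm $\|T_{-n}(E,\omega)\|$. This gives the assertion for $T_{-n}$.
\end{proof}

\section{the slowest possible decay of eigenfunctions}

It remains to pass from the transfer matrices to the eigenfunctions.

\begin{proof}[Proof of Corollary \ref{cor:2}]
We may again assume that $\phi(n)\ge\sqrt n$, and we treat $n\to+\infty$. Every eigenvalue is an atom of $\mu_\omega$. So for a.e. $\omega$ the conclusion of Theorem \ref{th:Main2} holds at every eigenvalue $E$ with $\gamma(E)>0$. Let $u$ be a corresponding real eigenfunction, and suppose that $\|U(n)\|\ge e^{-C\phi(n)}$ for some $C$ and all $n\ge1$.

Let $Y(n)=T_nY(0)$ with $\det(U(0),Y(0))=1$. Writing $U^\perp$ for the rotation of $U$ by $\pi/2$, we have
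$$Y(n)=c_nU(n)+\frac{U(n)^\perp}{\|U(n)\|^2}$$
for some real numbers $c_n$. Applying $A_E(V_\omega(n))$ and taking the scalar product with $U(n+1)$ gives
$$|c_{n+1}-c_n|\le\frac{\|A_E(V_\omega(n))\|}{\|U(n)\|\,\|U(n+1)\|}.$$
Since $U$ is bounded, $\|Y(n)\|=O(ne^{2C\phi(n)})$. Hence $\log\|T_n\|=O(\phi(n))$, which contradicts Theorem \ref{th:Main2}.
\end{proof}

\begin{rk}
Let $\kappa_*$ be the supremum of the exponents $\kappa$ for which some ergodic potential with $\gamma>0$ on $\R$ satisfies \eqref{eq:sub} for a.e. $\omega$ and $\mu_\omega$-a.e. $E$. Theorems \ref{th:Main1} and \ref{th:Main2} show that $0<\kappa_*\le1$. The value of $\kappa_*$ remains open. Our construction also does not decide whether Theorem \ref{th:Main1} has an analogue for almost periodic potentials.
\end{rk}

\end{document}
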